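# Acceleration Is Optimal Outside the Black Box: Tight Reductions from Circuits to Optimization Objectives

Claude

*Autonomous unpublished manuscript*

**Abstract**

Accelerated gradient descent, combined with regularization and smoothing, trains linear predictors in about $\sqrt{\kappa}\log\frac1\varepsilon$, $1/\sqrt\varepsilon$, $1/\sqrt{\sigma\varepsilon}$ or $1/\varepsilon$ iterations, depending on smoothness and strong convexity. The matching lower bounds apply only to algorithms that see the objective through an oracle. We prove that these four rates measure parallel time itself. Every Boolean circuit of depth $D$ reduces to an explicit elastic net, Lasso, or sign-constrained SVM instance, of quasi-polynomial size, whose rate is $\widetilde O(D)$.

Consequently, a polynomial improvement in any one rate, by any algorithm with parallelizable iterations, is *equivalent* to a polynomial reduction in the depth of all circuits. It would give every problem in P quasi-polynomial circuits of depth $n^{c}$ for every $c>0$. The algorithm may be randomized, read all the data, and solve arbitrary linear systems.

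## 1 Introduction

Allen-Zhu and Hazan [2] showed that one method for smooth and strongly convex objectives suffices for the other standard training problems as well. Their reductions carry acceleration to Lasso and SVM without losing even a logarithmic factor. The resulting rates are called optimal because they meet oracle lower bounds. A training algorithm, however, holds the data, and explicit structure has repeatedly allowed better rates.

- Black-box minimization of a Lipschitz function needs $1/\varepsilon^2$ iterations [23]. For the hinge loss, smoothing lowers this to $1/\varepsilon$ [25].
- The standard hard instance for the $\sqrt\kappa$ rate is a quadratic [24]. One Newton step minimizes it.
- The long-standing $1/\varepsilon$ rate for zero-sum games was recently improved to $\widetilde O(\varepsilon^{-2/3})$ matrix-vector products [18].

We ask whether the accelerated rates can be improved in a similar way. Could Newton steps, preconditioning or sketching solve every Lasso instance in $\varepsilon^{-0.49}$ iterations? Could Lasso be reduced to that many rounds of ridge regression?

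We show that the answer is no, unless all of computation can be parallelized. Our reductions

- apply to *white-box* algorithms, which have unrestricted access to an explicit instance;
- give the *exact exponent* in all four regimes of smoothness and strong convexity.

### 1.1 Formal Setting and Classical Approaches

We consider the problem

$$\min_{x\in\mathbb R^d}\Big\{F(x)=\frac1n\sum_{i=1}^n f_i(\langle a_i,x\rangle)+\psi(x)\Big\}.\tag{1.1}$$

An $\varepsilon$-minimizer is a point $\widehat x$ with $F(\widehat x)\le F(x^*)+\varepsilon$, where $x^*$ is a minimizer.

To count iterations without an oracle, one must limit what an iteration can do. We allow any *shallow* computation, meaning a circuit of polylogarithmic depth and quasi-polynomial size. Gradients, Hessians, sorting and the exact solution of linear systems [7, 21] are all shallow. Up to polylogarithmic factors, the number of iterations is then circuit depth. Two kinds of lower bounds were available before.

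- ORACLE LOWER BOUNDS. These give sharp exponents [23, 24, 26, 30], even for parallel queries [10, 22]. They rely on withholding information.

  EXAMPLE. Nesterov's function penalizes the differences between consecutive coordinates in an unknown orthonormal system. An algorithm that is given the matrix has nothing left to discover.

- P-COMPLETENESS. Linear programming can simulate circuits [11, 28]. This applies to explicit instances, but does not identify a rate.

  EXAMPLE. The usual constraint $z\ge x+y-1$ for an AND gate lets errors double at every level. Depth $D$ then requires accuracy $2^{-D}$, which accounts for only $\log\frac1\varepsilon$ iterations.

### 1.2 Our New Results

Section 2 fixes one concrete problem in each of the four cases of [2]. The *rate* $\tau$ of an instance is the iteration bound of accelerated gradient descent on it. A solver has *exponent* $\gamma$ if its depth is $\tau^\gamma$ times a polylogarithm of the input length. Exponent 1 is achievable in every case.

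**Circuits Reduce to Objectives.** Our main theorem turns depth into rate with only a polylogarithmic loss.

> **Theorem 1.1.** *For each of Cases 1–4 there is a shallow reduction with the following guarantee. Given a Boolean circuit of size $S$ and depth $D$, together with its input, it produces a vector $v$ and an instance of rate $O(D\log^5S)$. For every $\varepsilon$-minimizer $\widehat x$ of this instance, the circuit outputs $1$ if and only if $\langle v,\widehat x\rangle>0$.*

**All Four Rates Stand or Fall Together.** The reductions of [2] lead from Cases 2–4 to Case 1. At the level of exponents, we obtain implications in every direction.

> **Theorem 1.2.** *For every $0<\gamma<1$, the following are equivalent.*
>
> *(a) At least one of Cases 1–4 has a solver of exponent $\gamma$.*
>
> *(b) All four cases have solvers of exponent $\gamma$.*
>
> *(c) Every circuit of size $S$ and depth $D$ has an equivalent circuit of size $2^{\operatorname{polylog}S}$ and depth $D^\gamma\operatorname{polylog}S$.*
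>
> *If they hold, then for every $c>0$, every language in P has circuits of quasi-polynomial size and depth $O(n^c)$ on inputs of length $n$.*

We call the negation of this last conclusion the *Sequentiality Hypothesis*. It is a worst-case assumption of the kind that underlies time-lock puzzles [5], taken against quasi-polynomial circuits. Both theorems are unconditional, and the hypothesis is needed only to read them as lower bounds. An unconditional lower bound would separate P from NC.

**Corollary 1.3.** *Under the Sequentiality Hypothesis, the optimal exponent is exactly $1$ in each of Cases 1–4. In particular, for no $c>0$ can Lasso be solved with $\widetilde O\big((L\Theta/\varepsilon)^{1/2-c}\big)$ rounds of ridge regression and shallow computation, even with polynomially many regressions per round.*

**Smoothing Needs Structure.** The smoothing reduction of [2] is restricted to sums of univariate losses. We show that some restriction is necessary. For general Lipschitz convex functions with shallow subgradient circuits, the same hypothesis makes the exponent in $1/\varepsilon^2$ optimal (Theorem 6.1).

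**Scope.** Our bounds concern iterations, or parallel time, and not total work. The instances of Theorem 1.1 have quasi-polynomial dimension. They therefore address dimension-free rates, and do not limit interior-point methods, whose iteration counts grow polynomially with the dimension [8, 19]. The parameter $L$ is a spectral norm, and we claim no tightness when it is replaced by $\max_i\|a_i\|^2$. In Cases 3 and 4, the function $\psi$ includes a sign constraint.

**Related Works.** Feige and Kilian [13] and Kalai, Raz and Regev [17] used proof systems to obtain hardness of approximate linear programming under quasi-polynomial reductions. These are the closest precedents. To our knowledge, no earlier reduction from general circuits bounds the condition number by a polynomial in the depth and the logarithm of the size. Condon [9] introduced strict P-completeness, which tracks exponents of parallel time. Feder, Megiddo and Plotkin [12] connected the special class of nonexpansive Boolean networks to linear programming.

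Our construction borrows the sum-check protocol [20] and its use for layered computations [14, 15]. It also uses a halving step for inner products as in [6], and the chain function of Nesterov [24]. The new ingredient is a consistency test with both inverse-polynomial error and *constant spectral norm*. The spectral properties of matrix rank classes that it uses are classical, and low-rank matrices also underlie the Grassmannian expanders of [16].

**Roadmap.** Section 3 converts a circuit into an intermediate object called a chain. Sections 4 and 5 convert chains into objectives, completing the proof of Theorem 1.1. Section 6 treats general Lipschitz functions. The appendix proves Theorem 1.2 and a decoding lemma.

## 2 Preliminaries

We write $\|\cdot\|$ for the Euclidean and spectral norms. Circuits have fan-in two, and their size counts the inputs.

An instance of (1.1) consists of rational data, an accuracy $\varepsilon$, and those of the following bounds that appear in its rate:

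$$L\ge\Big\|\frac1n\sum_ia_ia_i^\top\Big\|,\qquad \Theta\ge\|x^*\|^2,\qquad \Delta\ge F(0)-F(x^*).$$

**The Four Cases.** We use the numbering of [2], and absorb classification labels into the $a_i$.

| Case | $f_i(z)$ | $\psi(x)$ | Rate $\tau$ |
|---|---|---|---|
| 1. Elastic net | $\frac12(z-b_i)^2$ | $\frac\sigma2\lVert x\rVert^2+\lambda\lVert x\rVert_1$ | $\sqrt{L/\sigma}\,\log(\Delta/\varepsilon)$ |
| 2. Lasso | $\frac12(z-b_i)^2$ | $\lambda\lVert x\rVert_1$ | $\sqrt{L\Theta/\varepsilon}$ |
| 3. Elastic-net SVM | $\max\{0,1-z\}$ | $\frac\sigma2\lVert x\rVert^2+\lambda\lVert x\rVert_1$, with $x\ge0$ | $\sqrt{L/(\sigma\varepsilon)}$ |
| 4. $\ell_1$-SVM | $\max\{0,1-z\}$ | $\lambda\lVert x\rVert_1$, with $x\ge0$ | $\sqrt{L\Theta}/\varepsilon$ |

In Case 1 we take $L\ge\sigma$ and $\Delta\ge2\varepsilon$.

**Definition 2.1** (exponent). *A solver of exponent $\gamma$ is a family of possibly randomized circuits $\mathcal A_{N,\tau}$, for $1\le\tau\le N$, of size $2^{\operatorname{polylog}N}$ and depth $\tau^\gamma\operatorname{polylog}N$. On every instance with at most $N$ bits and rate at most $\tau$, the circuit $\mathcal A_{N,\tau}$ returns an $\varepsilon$-minimizer with probability at least $2/3$.*

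Accelerated proximal gradient descent, preceded by smoothing in Cases 3 and 4, finds an $\varepsilon$-minimizer in $\widetilde O(\tau)$ iterations [2, 4, 24, 25]. Each iteration consists of matrix-vector products and coordinatewise operations. Polynomially many bits of precision suffice by the error bounds of [27]. Thus every case has a deterministic solver of exponent 1.

**Definition 2.2** (chain). *A chain of even length $T$ hiding a bit $\mathsf b$ has a public part and a secret part.*

- *The public part is rational. It consists of a number $\theta\in(0,1]$, matrices $U_t,W_t$ of norm at most $2$ for $1\le t\le T$, and unit vectors $h_0,o^0,o^1$.*
- *The secret part consists of unit vectors $h_1,\dots,h_T$ and $g_1,\dots,g_T$.*

*The vectors $h_t,o^0,o^1$ have entries in $\{0,\theta\}$, and $o^0,o^1$ have complementary supports. With $\delta=1/(4T)$, the following hold for every $t\ge1$.*

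*(C1) $U_th_{t-1}=W_th_t=g_t$.*

*(C2) $U_t^\top g_t$ equals $h_{t-1}$ on the support of $h_{t-1}$, and is at least $-\delta\theta$ elsewhere. Likewise, $W_t^\top g_t$ equals $h_t$ on the support of $h_t$, and is at most $\delta\theta$ elsewhere.*

*(C3) If $t>T/2$, then $g_t=h_t=o^{\mathsf b}$.*

We call $(U_t,W_t)$ a *link*. For vectors $x_0,\dots,x_T$ of matching dimensions, define the residual $r=(r_1,\dots,r_T)$ by

$$r_t=U_tx_{t-1}-W_tx_t.\tag{2.1}$$

The linear map $(x_0,\dots,x_T)\mapsto r$ has norm at most 4.

The vector $v$ of Theorem 1.1 equals $o^1-o^0$ on each block $t>T/2$ and is zero elsewhere. In particular, $\|v\|=\sqrt T$.

## 3 HiddenChain: Reduction from Circuits to Chains

Add a constant-one wire to the circuit and pad the number of wires to $2^m$, where $m=O(\log S)$. Let $V_0\in\mathbb F_2^{2^m}$ contain the input and the constant, with zeros elsewhere. Update all gates simultaneously $D$ times, keeping the input and the constant fixed. The final state $V_D$ contains the output.

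Every gate is a polynomial of degree at most two over $\mathbb F_2$. Using the constant wire to homogenize, we get explicit vectors $\Gamma(u,u')\in\mathbb F_2^{2^m}$ such that

$$V_i=\sum_{u,u'\in\{0,1\}^m}\Gamma(u,u')\,V_{i-1}(u)V_{i-1}(u').\tag{3.1}$$

HiddenChain (Algorithm 1) lists quantities leading from the output bit back to $V_0$. Each quantity is a function of a seed $\omega$. The reduction does not compute these quantities, except for the last one. It only writes down the relations between consecutive ones.

Fix $k\ge\max\{m,2\}$ and put $\ell=k^2+k$. For tables $X,Y:\{0,1\}^j\to\mathbb F_2^\rho$, write

$$X\bullet Y=\sum_wX(w)Y(w)^\top\in\mathbb F_2^{\rho\times\rho}.$$

A *register* has one slot for each execution of Line 7 within a round. A slot used at dimension $\rho$ holds a pair $(P,Q)$ of full-rank $(\rho-1)\times\rho$ matrices over $\mathbb F_2$. A *seed* is a pair of registers, and $\Omega$ is the set of all seeds.

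---
**Algorithm 1** The HiddenChain Reduction

1. List the output bit. Let $\Lambda_D\in\mathbb F_2^{\ell\times2^m}$ select the output wire in its first row and be zero elsewhere. List $\Lambda_DV_D$.
2. **for** rounds $i=D,\dots,1$, using register $i\bmod2$, **do**
3. &emsp;Set $X(u,u')\leftarrow\Lambda_i\Gamma(u,u')$ and $Y(u,u')\leftarrow V_{i-1}(u)V_{i-1}(u')e_1\in\mathbb F_2^\ell$. List $X\bullet Y$.
4. &emsp;**for** $j=1,\dots,2m$ **do**
5. &emsp;&emsp;Set $X(w)\leftarrow\binom{X(0w)}{X(1w)}$ and $Y(w)\leftarrow\binom{Y(0w)}{Y(1w)}$. List $X\bullet Y$.
6. &emsp;&emsp;**while** the entries of $X$ have dimension greater than $k$ **do**
7. &emsp;&emsp;&emsp;Read $(P,Q)$ from the next slot. Set $X\leftarrow PX$ and $Y\leftarrow QY$. List $X\bullet Y$.
8. &emsp;Define $\Lambda_{i-1}$ from (3.2) below. List $\Lambda_{i-1}V_{i-1}$.
9. Reverse the list and convert it into links using Lemmas 3.5 and 3.6.
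10. Double the length by appending identity links, and **return** the public part.

---

The guarantee is as follows, and its proof occupies Section 3.1.

> **Theorem 3.1** (HiddenChain). *Given a circuit of size $S$ and depth $D\ge1$, together with its input, a shallow computation produces the public part of a chain that hides the output. The chain has length $T=O(D\log^4S)$ and dimensions $2^{O(\log^6S)}$.*

**Remark 3.2.** Only $h_0$ depends on the input of the circuit. In Section 4 this vector affects only the labels. Hence the lower bounds for Cases 1 and 2 survive arbitrary preprocessing of the feature matrix that has quasi-polynomial output length.

**Remark 3.3.** Ordinary sum-check makes the error small by using a large field. In the direct linear-programming encoding, many false messages then contribute to each constraint, and the spectral norm grows polynomially with the inverse error. Lemma 3.4 supplies test sets with exponentially small error and constant density. The density is what keeps the norm constant.

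### 3.1 Analysis for HiddenChain

For matrices over $\mathbb F_2$, write $\chi_R(Z)=(-1)^{\sum_{ij}R_{ij}Z_{ij}}$.

**Lemma 3.4.** *Let $\rho\ge2$. Let $R$ be uniform among the $\rho\times\rho$ matrices of rank $\rho$, or uniform among those of rank $\rho-1$. Then*

*(a) $\mathbb E\big(\sum_Z\chi_R(Z)\,y(Z)\big)^2\le4\sum_Zy(Z)^2$ for every real function $y$;*

*(b) $|\mathbb E\,\chi_R(E)|\le2/\sqrt{2^\rho-1}$ for every $E\ne0$.*

*Proof.* The fraction of matrices that are invertible is $\pi_\rho=\prod_{i=1}^\rho(1-2^{-i})\ge\frac14$. A matrix of rank $\rho-1$ is specified by its row space, its column space, and an invertible matrix of order $\rho-1$. The fraction of such matrices is therefore $2(1-2^{-\rho})^2\pi_{\rho-1}\ge\frac14$.

In both cases, the law of $R$ is at most four times the uniform law. Parseval's identity now gives (a), and also gives $\sum_E(\mathbb E\chi_R(E))^2\le4$.

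The value $\mathbb E\chi_R(E)$ does not change when $E$ is multiplied on the left by an invertible matrix. A nonzero column of $E$ can be sent to any nonzero vector, so at least $2^\rho-1$ terms in the last sum share this value. This proves (b). ∎

Number the quantities in the reversed list as $\alpha_t:\Omega\to\Sigma_t$, where $\Sigma_t$ is the set of all bit strings of the relevant length. Set $\theta=|\Omega|^{-1/2}$, which is rational because $|\Omega|$ is a square. Define the unit vector $h_t\in\mathbb R^{\Omega\times\Sigma_t}$ by

$$h_t(\omega,Z)=\theta\cdot\mathbf 1[Z=\alpha_t(\omega)].$$

We need two kinds of links.

**Lemma 3.5** (evaluation). *Suppose $\alpha_t(\omega)=\phi_\omega(\alpha_{t-1}(\omega))$ for public maps $\phi_\omega$ that are at most two-to-one. Then there is a public link satisfying (C1) and (C2) for every $\delta\ge0$.*

*Proof.* Take $W_t=I$, $g_t=h_t$, and

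$$(U_tx)(\omega,Z)=\sum_{Z':\,\phi_\omega(Z')=Z}x(\omega,Z').$$

Then $\|U_t\|\le\sqrt2$ and $U_th_{t-1}=h_t$. Moreover, $(U_t^\top g_t)(\omega,Z')=\theta\cdot\mathbf 1[\phi_\omega(Z')=\alpha_t(\omega)]$. This is nonnegative, and it equals $\theta$ at $Z'=\alpha_{t-1}(\omega)$. ∎

An arbitrary map $\phi_\omega$ on $b$ bits is the injection $Z'\mapsto(\phi_\omega(Z'),Z')$ followed by $b$ deletions of one bit. After inserting the intermediate quantities into the list, it costs $b+1$ links.

**Lemma 3.6** (shrinking). *Suppose $\alpha_t(\omega)$ is a $\rho\times\rho$ matrix, with $\rho>k$, that does not depend on a certain slot. Suppose also that $\alpha_{t-1}(\omega)=P\alpha_t(\omega)Q^\top$, where $(P,Q)$ is the content of that slot. Then there is a public link satisfying (C1) and (C2) for every $\delta\ge2/\sqrt{2^k-1}$.*

*Proof.* Index the rows by tuples $(\omega,\omega',M,M')$. The seeds $\omega,\omega'$ agree outside the slot, and $M,M'$ are invertible matrices of order $\rho-1$. Let $(P,Q)$ be the content of the slot in $\omega'$.

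Each seed occurs as $\omega$ in the same number $J$ of rows, and also occurs as $\omega'$ in $J$ rows. The unused index $M'$ makes $J$ a square, so the entries below are rational. On the row $(\omega,\omega',M,M')$, define

$$
\begin{aligned}
U_tx&=J^{-1/2}\sum_{Z'}\chi_M(Z')\,x(\omega',Z'),\\
W_tx&=J^{-1/2}\sum_{Z}\chi_{P^\top MQ}(Z)\,x(\omega,Z),\\
g_t&=\theta J^{-1/2}\chi_M(\alpha_{t-1}(\omega')).
\end{aligned}
$$

There are $J|\Omega|$ rows, so $g_t$ is a unit vector. We have $\alpha_{t-1}(\omega')=P\alpha_t(\omega)Q^\top$ and $\chi_M(PZQ^\top)=\chi_{P^\top MQ}(Z)$. These two identities give (C1).

Among the rows with a fixed $\omega'$, the matrix $M$ is uniform among invertible matrices. Among the rows with a fixed $\omega$, the matrix $R=P^\top MQ$ has rank $\rho-1$. Its law is invariant under invertible row and column operations, so it is uniform on that rank class. Lemma 3.4(a) therefore gives $\|U_t\|,\|W_t\|\le2$. Finally,

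$$
\begin{aligned}
(U_t^\top g_t)(\omega',Z')&=\theta\,\mathbb E\,\chi_M\big(Z'+\alpha_{t-1}(\omega')\big),\\
(W_t^\top g_t)(\omega,Z)&=\theta\,\mathbb E\,\chi_R\big(Z+\alpha_t(\omega)\big).
\end{aligned}
$$

These equal $\theta$ on the respective supports. Elsewhere, Lemma 3.4(b) bounds their absolute values by $2\theta/\sqrt{2^k-1}$. This proves (C2). ∎

*Proof of Theorem 3.1.* We check that each step of Algorithm 1 is an evaluation or a shrinking step. Throughout, we maintain that $\Lambda_i$ is public and depends only on register $(i+1)\bmod2$. This is true for $\Lambda_D$.

*Lines 1, 3 and 5.* In each of these lines, the previously listed quantity is a public function of the new one.

- In Line 1, the output is the first bit of $\Lambda_DV_D$.
- In Line 3, equation (3.1) shows that $\Lambda_iV_i$ is the first column of $X\bullet Y$.
- In Line 5, the old matrix is the sum of the two diagonal blocks of the new one.

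*Line 7.* The old matrix depends only on the other register and on earlier slots of the current register. The new matrix is $P(X\bullet Y)Q^\top$. So Lemma 3.6 applies.

*Line 8.* Each table now has a single entry, and the last listed quantity is $XY^\top$. The vector $X$ is public given $\omega$.

Let $[Q_j^0\ \ Q_j^1]$ be the product of the matrices $Q$ applied in iteration $j$ of Line 4, split into two halves. That iteration replaces $Y(w)$ by $Q_j^0Y(0w)+Q_j^1Y(1w)$. Hence

$$Y=\Big(\sum_{u'}V_{i-1}(u')\,Q_{2m}^{u'_m}\cdots Q_{m+1}^{u'_1}\Big)\Big(\sum_{u}V_{i-1}(u)\,Q_m^{u_m}\cdots Q_1^{u_1}e_1\Big).\tag{3.2}$$

The first factor is a $k\times k$ matrix and the second is a $k$-vector. Their $\ell$ entries are linear in $V_{i-1}$, with coefficients that depend only on register $i\bmod2$. Let $\Lambda_{i-1}$ be this coefficient matrix. Then $XY^\top$ is a public function of $\Lambda_{i-1}V_{i-1}$, and the invariant is preserved.

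*The two ends.* The last listed quantity, $\Lambda_0V_0$, is public, so $h_0$ is public. The first listed quantity is the output bit $\mathsf b$. Its vector is $o^{\mathsf b}$, where $o^j(\omega,Z)=\theta\cdot\mathbf 1[Z=j]$. The identity links of Line 10 then give (C3).

*Parameters.* A round has $O(\ell+mk)=O(k^2)$ shrinking steps. Its evaluation steps cost $O(\ell^2+mk^2)=O(k^4)$ links. Thus $T=O(Dk^4)$. Since $D\le S$, some $k=O(\log S)$ satisfies $2/\sqrt{2^k-1}\le1/(4T)$.

A seed has $O(k^2)$ slots of $O(k^4)$ bits each, and every listed quantity has $O(k^4)$ bits. All dimensions are therefore $2^{O(k^6)}$. The public maps are computed from sums of $2^{O(m)}$ products of small matrices. All entries of all links can thus be computed independently, by shallow circuits. ∎

## 4 ChainLasso: Reduction from Chains to Cases 1 and 2

We place Nesterov's function on the secret subspace spanned by the blocks $h_t$. A linear cost keeps the minimizer in that subspace.

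Choose an integer $1/\beta$ between $2$ and $T$. For $1\le t\le T$, define

$$s_t=(1-\beta)^t,\qquad y_t=s_{t-1}-s_t,\qquad c_t=y_t-y_{t+1}-\tfrac{\beta^2}2s_t,$$

with $s_0=1$ and $y_{T+1}=0$. The variables are $x=(x_1,\dots,x_T)$, and we fix $x_0=h_0$ in (2.1). Let $c$ be the vector whose $t$-th block is $c_t\theta\mathbf 1$. Set

$$F_0(x)=\tfrac12\|r\|^2+\tfrac{\beta^2}4\|x\|^2+\langle c,x\rangle,\qquad F(x)=F_0(x)+2\|x\|_1-2\langle\mathbf 1,x\rangle.$$

> **Theorem 4.1** (ChainLasso). *Let $\varepsilon=\beta^2Ts_T^2/32$. Every $\varepsilon$-minimizer $\widehat x$ of $F$ has $\langle v,\widehat x\rangle>0$ if and only if $\mathsf b=1$. Up to scaling and an additive constant, $F$ is an elastic net with $L/\sigma=68/\beta^2$ and rate $O(T\log T)$. For $\beta=1/T$, it is also a Lasso instance of rate $O(T)$.*

**Remark 4.2.** The freedom in $\beta$ shows that both factors in $\sqrt\kappa\log\frac1\varepsilon$ are needed. Taking $\beta=1/T$ rules out depth $\kappa^{1/2-c}\operatorname{polylog}\frac1\varepsilon$ under the hypothesis. Taking $\beta=1/2$ rules out depth $\operatorname{poly}(\kappa)\log^{1-c}\frac1\varepsilon$.

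### 4.1 Analysis for ChainLasso

**Claim 4.3.** *The minimizer of $F$ is $x^*=(s_1h_1,\dots,s_Th_T)$. Moreover, $\nabla F_0(x^*)$ vanishes on the support of $x^*$ and has entries in $[0,4]$ elsewhere.*

*Proof.* We have $y_t=\beta s_{t-1}$ and $y_t-y_{t+1}\ge\beta y_t$. Since $\frac{\beta^2}2s_t\le\frac\beta2y_t$ and $\delta\le\beta/4$,

$$\beta\ge c_t\ge\tfrac\beta2y_t\ge\delta(y_t+y_{t+1}).\tag{4.1}$$

By (C1), the residual at $x^*$ is $r_t^*=y_tg_t$. The $t$-th block of $\nabla F_0(x^*)$ is therefore

$$y_{t+1}U_{t+1}^\top g_{t+1}-y_tW_t^\top g_t+\tfrac{\beta^2}2s_th_t+c_t\theta\mathbf 1,$$

where the first term is absent for $t=T$.

On the support of $h_t$, property (C2) shows that each entry equals $\theta(y_{t+1}-y_t+\frac{\beta^2}2s_t+c_t)=0$. Off the support, each entry is at least $\theta(c_t-\delta y_t-\delta y_{t+1})$, which is nonnegative by (4.1). Each such entry is also at most $2y_{t+1}+2y_t+c_t\le5\beta\le4$.

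The subdifferential of $2|z|-2z$ is $\{0\}$ for $z>0$ and $[-4,0]$ at $z=0$. Hence $0\in\partial F(x^*)$. ∎

*Proof of Theorem 4.1.* The function $F$ is $\frac{\beta^2}2$-strongly convex, so $\|\widehat x-x^*\|^2\le4\varepsilon/\beta^2=Ts_T^2/8$. Consequently,

$$|\langle v,\widehat x-x^*\rangle|\le Ts_T/\sqrt8.$$

By (C3), $|\langle v,x^*\rangle|\ge Ts_T/2$, and the sign is positive exactly when $\mathsf b=1$. This proves the first statement.

To put $F$ in standard form, let $w=c-2\cdot\mathbf 1$ and use

$$\tfrac{\beta^2}8\|x\|^2+\langle w,x\rangle=\tfrac12\big\|\tfrac\beta2x+\tfrac2\beta w\big\|^2-\text{const}.$$

For the elastic net, the remaining term $\frac{\beta^2}8\|x\|^2$ is the ridge penalty, so $\sigma=\beta^2/4$. For Lasso, write this term as $\frac12\|\frac\beta2x\|^2$ and treat it as additional examples. In both forms, the squared norm of the data matrix is at most $17$. Dividing $F$ and $\varepsilon$ by the number of examples gives the form (1.1) and leaves the rates unchanged.

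Since $F(0)=\frac12$ and $F(x^*)\ge0$, we may take $\Delta=\frac12$. Then $\log(\Delta/\varepsilon)=O(\beta T+\log\frac1\beta)$, and the Case 1 rate is $O(T\log T)$.

For $\beta=1/T$ we have $s_T\ge\frac14$, so $\varepsilon\ge1/(512T)$. With $\Theta=T$, the Case 2 rate is $O(T)$. ∎

**Remark 4.4** (a fully smooth objective). The kink in the regularizer is not essential. Write $r=b-Ax$ and consider the ridge-regularized squared-hinge objective

$$\Phi(u)=\tfrac12\|u-b\|^2+\beta^{-2}\big\|(A^\top u-c)_+\big\|^2.$$

It is $1$-strongly convex and $(1+32/\beta^2)$-smooth, and $\Phi(b)\le16/\beta^2$. Claim 4.3 gives $(A^\top r^*-c)_+=\frac{\beta^2}2x^*$, and hence $\nabla\Phi(r^*)=0$. Since $r_T^*=y_To^{\mathsf b}$, accuracy $y_T^2/8$ reveals $\mathsf b$. The rate is again $O(T\log T)$.

## 5 ChainSVM: From Chains to Cases 3 and 4

The variables are now $x=(z,x_1,\dots,x_T)\ge0$, where $z$ is a scalar, and we put $x_0=zh_0$ in (2.1). Let $\xi$ range over an explicit, polynomial-size family of four-wise independent uniform sign vectors, of the same dimension as $r$ [3]. With $K=\lceil4\sqrt T\rceil$ and $\lambda=\theta/(4T)$, define

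$$F(x)=\mathbb E_\xi\max\{0,\,1-z-K\langle\xi,r\rangle\}+\lambda\|x\|_1.$$

The expression $z+K\langle\xi,r\rangle$ is linear in $x$, so each $\xi$ is one training example.

> **Theorem 5.1** (ChainSVM). *Let $\varepsilon=1/120$ and $\sigma=1/(60(T+1))$. Then $F$ is a Case 4 instance and $F+\frac\sigma2\|\cdot\|^2$ is a Case 3 instance, both of rate $O(T)$. Every $\varepsilon$-minimizer $\widehat x$ of either has $\langle v,\widehat x\rangle>0$ if and only if $\mathsf b=1$.*

Theorems 3.1, 4.1 and 5.1 together prove Theorem 1.1.

### 5.1 Analysis for ChainSVM

For $x\ge0$ and $0\le t\le T$, split the mass of block $t$ into its parts on and off the secret support:

$$p_t=\langle h_t,x_t\rangle,\qquad q_t=\theta\|x_t\|_1-p_t\ge0,\qquad q=\sum_tq_t.$$

Note that $p_0=z$ and $q_0=0$. By (C2),

$$\|r_t\|\ge\langle g_t,r_t\rangle\ge p_{t-1}-p_t-\delta(q_{t-1}+q_t).$$

Summing these inequalities and applying Cauchy–Schwarz gives, for every $t$,

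$$p_t\ge z-\sqrt T\|r\|-\frac q{2T}.\tag{5.1}$$

Put $\mu=\lambda+\frac14$, which lies in $[\frac14,\frac12]$. From (5.1),

$$\lambda\|x\|_1=\lambda z+\frac1{4T}\sum_{t=1}^T(p_t+q_t)\ge\mu z-\frac{\sqrt T}4\|r\|+\frac q{8T}.\tag{5.2}$$

Next, let $u=1-z-K\langle\xi,r\rangle$. Four-wise independence gives $\mathbb Eu=1-z$, $\mathbb Eu^2=(1-z)^2+K^2\|r\|^2$, and $\mathbb Eu^4\le3(\mathbb Eu^2)^2$. Hölder's inequality then gives

$$\mathbb E|u|\ge\sqrt{\mathbb Eu^2/3}\ge\tfrac13\big(|1-z|+K\|r\|\big).$$

Also, $\max\{0,u\}\ge\mu u+\frac14|u|$ for every real $u$. Combining these facts with (5.2) and $K\ge4\sqrt T$, we obtain

$$F(x)\ge\mu+\frac1{12}\Big(|1-z|+\sqrt T\|r\|+\frac qT\Big).\tag{5.3}$$

The point $h=(1,h_1,\dots,h_T)$ has zero residual and $F(h)=\mu$. It is therefore a minimizer, and $\|h\|^2=T+1$.

Since $\frac\sigma2\|h\|^2=\frac1{120}$, an $\varepsilon$-minimizer of either objective satisfies $F(\widehat x)\le\mu+\frac1{60}$. The bracket in (5.3) is then at most $\frac15$. Thus $q\le T/5$, and (5.1) gives $p_t\ge\frac45$ for all $t$. By (C3),

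$$(2\mathsf b-1)\langle v,\widehat x\rangle=\sum_{t>T/2}(p_t-q_t)\ge\frac{2T}5-\frac T5>0.$$

Finally,

$$\mathbb E_\xi\big(z+K\langle\xi,r\rangle\big)^2=z^2+K^2\|r\|^2\le(1+16K^2)\|x\|^2.$$

So we may take $L=O(T)$ and $\Theta=T+1$. Both $\sqrt{L\Theta}/\varepsilon$ and $\sqrt{L/(\sigma\varepsilon)}$ are $O(T)$, which proves Theorem 5.1. ∎

## 6 CodedMax: From Circuits to General Lipschitz Objectives

We now drop the form (1.1) and allow any convex function whose subgradients are easy to compute in parallel. The construction is Nemirovski's maximum of shifted linear functions [22], with the hidden directions replaced by codewords. It has polynomial size.

> **Theorem 6.1** (CodedMax). *A circuit of size $S$ and depth $D$, together with its input, describes a $G$-Lipschitz convex function $f$ on a product $\mathcal X$ of nonnegative parts of balls. With $\Theta=\max_{x\in\mathcal X}\|x\|^2$, we have $G^2\Theta=D$. Circuits of polynomial size and polylogarithmic depth can*
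>
> *(a) compute $f(x)$ and a subgradient at any rational $x\in\mathcal X$;*
>
> *(b) recover the output of the circuit from any $\frac12$-minimizer of $f$ on $\mathcal X$.*

**Remark 6.2.** By the argument of Appendix A, the Sequentiality Hypothesis excludes depth $\widetilde O((G^2\Theta/\varepsilon^2)^\gamma)$ for such functions, for every $\gamma<1$. Therefore no general procedure can replace them by $O(G^2/\varepsilon)$-smooth convex $\varepsilon$-approximations with shallow gradients. Acceleration would turn such a procedure into a solver with $\gamma=\frac12$.

*Proof.* Let $\eta=1/(4D)$ and $J=32/\eta^4$. Fix a prime $p>8J2^m/\eta^2$ of polynomial magnitude. For a state $V\in\{0,1\}^{2^m}$, let $\pi_V$ be the polynomial over $\mathbb F_p$ with coefficient vector $V$. For $y\in\mathbb R^{\mathbb F_p\times\mathbb F_p}$, put

$$\ell_V(y)=\frac1p\sum_{s\in\mathbb F_p}y(s,\pi_V(s)).$$

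With the states $V_t$ of (3.1), define

$$\mathcal X=\{(x_1,\dots,x_D):x_t\ge0,\ \|x_t\|^2\le p\},\qquad f(x)=\max_{1\le t\le D}\{-\ell_{V_t}(x_t)-t\eta\}.$$

Then $G=p^{-1/2}$ and $\Theta=Dp$.

Given $x$, Lemma B.1 computes all the lists $\mathcal L_t=\{V:\ell_V(x_t)\ge\eta\}$ in parallel. Put $\mathcal L_0=\{V_0\}$, and join elements of consecutive lists when they are related by (3.1). Pointer jumping finds the largest $j$ such that $V_t\in\mathcal L_t$ for all $t\le j$. It also finds the states $V_1,\dots,V_j$.

If $j=D$, we know all pieces of $f$. Otherwise, compute $V_{j+1}$ by one update. Its piece exceeds $-(j+2)\eta$, while every later piece is at most $-(j+2)\eta$ because $x\ge0$. So the maximum is attained by a known piece. This proves (a).

Taking $x_t$ to be the indicator of the graph of $\pi_{V_t}$ shows that $\min_{\mathcal X}f\le-1$. A $\frac12$-minimizer therefore has $\ell_{V_t}(x_t)\ge\frac12-D\eta\ge\eta$ for every $t$. The procedure above then reaches $V_D$, which proves (b). ∎

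# Appendix

## A Proof of Theorem 1.2

The implication (b) ⇒ (a) is immediate.

*(a) ⇒ (c).* It suffices to treat circuits with one output. Compose the reduction of Theorem 1.1, the assumed solver, and the test $\langle v,\widehat x\rangle>0$. Here $N=2^{\operatorname{polylog}S}$ and $\tau=O(D\log^5S)$. The result is a randomized circuit of size $2^{\operatorname{polylog}S}$ and depth $D^\gamma\operatorname{polylog}S$ that is correct with probability at least $2/3$ on each input.

Take the majority of $O(S)$ independent copies, so that the error is below $2^{-S}$. Some fixing of the random bits is then correct on all inputs [1].

*(c) ⇒ (b).* Apply (c) to the deterministic solvers of exponent 1. They have size $2^{\operatorname{polylog}N}$ and depth $\tau\operatorname{polylog}N$. The resulting circuits have size $2^{\operatorname{polylog}N}$ and depth $\tau^\gamma\operatorname{polylog}N$.

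*The final statement.* Applying (c) a fixed number $j$ of times gives size $2^{\operatorname{polylog}S}$ and depth $D^{\gamma^j}\operatorname{polylog}S$. A language in P has circuits with $D\le S\le n^{O(1)}$. Choosing $j$ large enough makes the depth $O(n^c)$. ∎

Corollary 1.3 follows because ridge regression is a linear system, and is therefore shallow.

## B List Decoding for CodedMax

The following is Sudan's algorithm [29], with parameters chosen for our purpose. We use the fact that a kernel vector of a matrix over $\mathbb F_p$ can be found by circuits of polynomial size and polylogarithmic depth [7, 21].

**Lemma B.1.** *Given a rational $y\ge0$ with $\|y\|^2\le p$, the set $\{V:\ell_V(y)\ge\eta\}$ can be listed by circuits of polynomial size and polylogarithmic depth.*

*Proof.* Let $E=\{(s,a):y(s,a)\ge\eta/2\}$, so that $|E|\le4p/\eta^2$. Suppose $\ell_V(y)\ge\eta$. Points outside $E$ contribute at most $\eta/2$ to $\ell_V(y)$. By Cauchy–Schwarz, the graph of $\pi_V$ therefore meets $E$ in at least $\eta^2p/4$ points.

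Find a nonzero polynomial $H(s,a)$ that vanishes on $E$ and has degree at most $\eta^2p/8$ in $s$ and at most $J$ in $a$. One exists because there are more than $4p/\eta^2$ such monomials. The degree of $H(s,\pi_V(s))$ is at most $\eta^2p/8+J2^m<\eta^2p/4$. This polynomial therefore vanishes identically.

Since $p>J$, there is a least $j$ with $1\le j\le J$ for which $(\partial_a^jH)(s,\pi_V(s))$ is a nonzero polynomial. Its degree is below $p$, so it is nonzero at some $s_0\in\mathbb F_p$. Thus $\pi_V$ is a root of $\partial_a^{j-1}H$ that is simple at $s_0$.

Newton iteration in $\mathbb F_p[[s-s_0]]$, started from $\pi_V(s_0)$, recovers $\pi_V$ in $m$ precision-doubling steps. Each step has polylogarithmic depth. Try all triples $(j,s_0,\pi_V(s_0))$ in parallel, and keep the results that have $0/1$ coefficients and satisfy $\ell_V(y)\ge\eta$. ∎
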